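\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1.0in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\circl}{\mathbb{S}^1}
\newcommand{\gens}{\mathcal{S}}
\newcommand{\anchors}{\mathcal{A}}
\newcommand{\bounded}{\mathcal{B}}
\newcommand{\minset}{\mathcal{M}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{R})}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem*{theoremA}{\bf Theorem A}
\newtheorem*{theoremB}{\bf Theorem B}
\newtheorem*{corollaryB}{\bf Corollary to Theorem B}
\newtheorem*{theoremC}{\bf Theorem C}
\newtheorem*{theoremD}{\bf Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{remark}[theorem]{\bf Remark}

\begin{document}

\title[Hector's conjecture and ergodicity on the circle]{Hector's finiteness conjecture in class $C^{2+\alpha}$ and ergodicity of minimal analytic actions on the circle}
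\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an exceptional minimal set of a codimension one foliation of class $C^{2+\alpha}$, $\alpha>0$, on a closed manifold contains only finitely many semi-proper leaves. Likewise, a minimal Cantor set of a finitely generated group of $C^{2+\alpha}$ circle diffeomorphisms has only finitely many orbits of gaps. This settles a conjecture of Hector in every H\"older class above $C^2$. We also prove that every minimal action of a finitely generated group of real-analytic circle diffeomorphisms is ergodic for the Lebesgue measure, which is the analytic case of a conjecture of Ghys and Sullivan.

Both results come from one separation estimate. It shows that elements close to the identity cannot move the places where the derivatives of the whole group are bounded.
\end{abstract}

\maketitle

\section{Introduction}

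\subsection{Setting}
Let $G$ be a finitely generated group of diffeomorphisms of the circle $\circl=\R/\Z$ with no finite orbit. Then $G$ has a unique minimal set $\Lambda$. Either $\Lambda=\circl$, and the action is called {\em minimal}, or $\Lambda$ is a Cantor set, called an {\em exceptional minimal set}. The components of $\circl\setminus\Lambda$ are the {\em gaps}.

In the same way, a minimal set of a codimension one foliation is {\em exceptional} if it is transversely a Cantor set. A leaf of such a set is {\em semi-proper} if it passes through an endpoint of a gap in some transversal.

The following two conjectures date from the 1970s and 1980s; see \cite{schweitzer,DKN1,DKN2}, \cite[Section 3.5]{navas-book}, and \cite[Section 6]{navas-icm}. They are usually stated in class $C^2$.

\vspace{0.05in}
\noindent
{\bf Hector's conjecture:} An exceptional minimal set of $G$ has finitely many orbits of gaps. More generally, an exceptional minimal set of a codimension one foliation of a closed manifold has finitely many semi-proper leaves.

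\vspace{0.05in}
\noindent
{\bf Ghys--Sullivan ergodicity conjecture:} If $G$ acts minimally, then it acts {\em ergodically}, i.e.\ every invariant measurable set has zero or full Lebesgue measure.

\vspace{0.1in}
\noindent
{\bf Main goal:} We prove the first conjecture in class $C^{2+\alpha}$ for every $\alpha>0$, and the second one for real-analytic diffeomorphisms.

\vspace{0.1in}
Throughout the paper $0<\alpha\le1$, diffeomorphisms preserve orientation, and foliations are transversely oriented. For the two conjectures this is no loss of generality, since one can pass to a subgroup of index two or to a double cover.

\subsection{Bounded/unbounded dichotomy}
For $x\in\Lambda$ let
\begin{align}\label{EQN:WEIGHT}
w(x)=\Big(\sup_{g\in G}g'(x)\Big)^{-1}\in[0,1].
\end{align}
The chain rule gives $w(g(x))=g'(x)\,w(x)$. We will use the two sets
\begin{align*}
\bounded=\{x\in\Lambda \,:\, w(x)>0\} \qquad\mbox{and}\qquad \NE=\{x\in\Lambda\,:\, w(x)=1\}.
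\end{align*}
The invariant set $\bounded$, on which the derivatives are bounded, is a pointwise version of a Fatou set. The points of $\NE$ are the {\em non-expandable points} of Deroin, Kleptsyn, and Navas \cite{DKN1}. Following them, we say that a minimal action has {\em Property $(\star)$} if every $x\in\NE$ is a fixed point, isolated on the right, of some element of $G$, and also a fixed point, isolated on the left, of some element of $G$. For analytic groups this just means that every point of $\NE$ has non-trivial stabilizer.

\subsection{Locally non-discrete/discrete dichotomy}
The group $G$ is {\em locally non-discrete} if some sequence in $G\setminus\{{\rm id}\}$ converges to the identity in the $C^1$ topology on some open arc. Otherwise it is {\em locally discrete}. Rebelo and Roeder \cite{RR} play two similar dichotomies against each other for automorphism groups of cubic surfaces.

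\subsection{Main results}

\begin{theoremA}
\mbox{}
\begin{itemize}
\item[(i)] An exceptional minimal set of a finitely generated group of $C^{2+\alpha}$ circle diffeomorphisms has only finitely many orbits of gaps.
\item[(ii)] An exceptional minimal set of a codimension one, transversely $C^{2+\alpha}$ foliation of a closed manifold contains only finitely many semi-proper leaves.
\end{itemize}
\end{theoremA}

Theorem A is a non-linear version of the fact that a finitely generated Fuchsian group has finitely many funnels. The next statement corresponds to the finiteness of cusps.

\begin{theoremB}
Let $G$ be a finitely generated group of $C^{2+\alpha}$ circle diffeomorphisms that preserves no probability measure. Then there is $C>0$ such that for every $\delta\in(0,1]$ we have
\begin{align*}
\#\{x\in\Lambda\,:\,w(x)\ge\delta\}\le C/\delta.
\end{align*}
In particular, $\NE$ is finite, $\bounded$ is the union of the orbits of the points of $\NE$, and $\sum_{x\in\bounded}w(x)^t<\infty$ for every $t>1$.
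\end{theoremB}

\begin{corollaryB}
Let $G$ be as in Theorem B and let $x\in\bounded$. If $g_n\in G$ satisfy $g_n(x)\to x$ and $g_n'(x)\to1$, then $g_n(x)=x$ for all large $n$.
\end{corollaryB}

For analytic groups, the ergodicity conjecture had been reduced in \cite{DKN2,FK,AFK} to groups with one end that are not finitely presented or that have torsion of unbounded order. Theorem B allows us to treat all groups with one end.

\begin{theoremC}
Let $G$ be a finitely generated group of real-analytic circle diffeomorphisms acting minimally. Then $G$ acts ergodically. Moreover, if $G$ preserves no probability measure, then it has Property~$(\star)$.
\end{theoremC}

\subsection{Strategy for the proofs}
We treat groups and holonomy pseudogroups together, under the name of {\em systems}. We also treat gaps and points of $\bounded$ together, under the name of {\em anchors}. An anchor $I$ has a weight $w(I)\in(0,1]$ that transforms like a length. For a point it is given by (\ref{EQN:WEIGHT}), and for a gap it is the length of the gap divided by the greatest length in its orbit. The precise definitions are in Section~\ref{SEC:BASIC}.

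\begin{theoremD}
For every expansive system of class $C^{2+\alpha}$ there is $\kappa>0$ with the following property. Let $I$ and $I'$ be distinct members of a family of anchors that lie in an arc of length at most $\kappa\min\{w(I),w(I')\}$. Then no point of $\Lambda$ lies strictly between them in that arc.
\end{theoremD}

To a pair of anchors we attach a number $\lambda$ that is invariant under M\"obius maps. A counterexample to Theorem D gives a pair with small $\lambda$. Some word expands the arc between the two anchors to a definite size, and along that word $\lambda$ must become large. Since the generators are nearly M\"obius on small arcs, this takes so many steps that the pair must come back almost to a position that it has occupied long before. On the other hand, we choose the word to be the shortest one among {\em all} pairs with small $\lambda$. An almost return would then provide a shorter word, either for the same pair or for the new pair formed by an anchor and its displaced copy.

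\subsection{Open problems}
Our proof does not reach class $C^2$; see Remark~\ref{REM:C2}. We also leave open the ergodicity conjecture for non-analytic groups, and the companion conjecture of Ghys and Sullivan that exceptional minimal sets have zero Lebesgue measure.

\subsection{Structure of the paper}
Section~\ref{SEC:RELATED} discusses earlier work and the ideas that we borrow from it. Section~\ref{SEC:BASIC} introduces systems, escape times, and anchors. Theorem D is proved in Section~\ref{SEC:SEPARATION}, Theorems A and B in Section~\ref{SEC:FINITENESS}, and Theorem C in Section~\ref{SEC:ONE_END}.

\section{Related works}\label{SEC:RELATED}

To the best of our knowledge, the earlier results on Hector's conjecture are of two kinds:
\begin{itemize}
\item[(i)] Results that assume additional dynamical structure, notably the theorem of Cantwell and Conlon \cite{CC} on Markov minimal sets.
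\item[(ii)] The theorem of Deroin, Kleptsyn, and Navas \cite{DKN2} for groups of real-analytic diffeomorphisms. It relies on Ghys' theorem \cite{ghys-euler} that such a group is virtually free when it has an exceptional minimal set.
\end{itemize}
We know of no earlier proof for $C^\infty$ groups or for analytic foliations.

The ergodicity conjecture was known in the following cases; see \cite[Section 6]{navas-icm}.
\begin{itemize}
\item[(i)] In class $C^2$: for a single diffeomorphism (Katok and Herman), for expanding actions (Sullivan), for groups generated by elements close to rotations (Navas), and for actions with Property $(\star)$ \cite{DKN1}. The finiteness of $\NE$ is also proved in \cite{DKN1}, assuming Property $(\star)$.
\item[(ii)] In class $C^\omega$: for virtually free groups \cite{DKN2}, for groups with infinitely many ends \cite{AFK}, and for finitely presented groups with one end and torsion of bounded order \cite{FK}.
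\end{itemize}
Our proof of Theorem C uses \cite{DKN1,DKN2,AFK}. For groups with one end, we follow the idea of Filimonov and Kleptsyn \cite{FK} of building an invariant projective structure from limits of Schwarzian derivatives. The new input is the convergence of $\sum w(x)^2$ given by Theorem B.

\subsection{Relationship to the work of J. Rebelo and R. Roeder}
Our proof resembles an argument in \cite{RR}. It is shown there that, on a Fatou component, either the group acts properly discontinuously or some sequence of its elements converges to the identity. In \cite[Theorem~H]{RR}, elements close to the identity on a Fatou component are then ruled out by confronting them with escape to infinity.

Here the anchors play the role of the Fatou set, and escape to a definite size replaces escape to infinity. There is one important difference. In \cite{RR}, as in \cite{DKN2,AFK}, the argument runs through Ghys' iterated commutators \cite{ghys-identity}. Our elements close to the identity come from the pigeonhole principle, which is why Theorems A and B need neither analyticity nor a group structure.

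\subsection{Relationship to Fuchsian groups and to cross-ratio estimates}
For a Fuchsian group with cusps, $w(x)$ is comparable to the diameter of a horoball at $x$. Theorem D is then a form of Shimizu's lemma \cite{shimizu}, and our number $\lambda$ is modeled on Penner's $\lambda$-length \cite{penner}. Lemma~\ref{LEM:DISTORTION} is a standard cross-ratio estimate; see \cite[Chapter IV]{MS}. The use of shortest words to limit overlaps of intervals is classical, and appears in the usual proofs of Sacksteder's theorem \cite{sacksteder,navas-book}.

\section{Basic properties of systems and anchors}\label{SEC:BASIC}

\subsection{Systems}
We denote the length of an arc $J$ by $|J|$.

\begin{definition}
A {\em system} of class $C^{2+\alpha}$ consists of a set $\Lambda\subset\circl$, which is either $\circl$ or a Cantor set, and of a finite set $\gens=\gens^{-1}$ of $C^{2+\alpha}$ diffeomorphisms $s:U_s\to U_{s^{-1}}$, such that:
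\begin{enumerate}
\item each $U_s$ is either $\circl$ or a closed arc whose endpoints are not in $\Lambda$,
\item $s(\Lambda\cap U_s)=\Lambda\cap U_{s^{-1}}$ for each $s\in\gens$, and
\item the orbit of each point of $\Lambda$ is dense in $\Lambda$.
\end{enumerate}
\end{definition}

A {\em word} $g=s_n\cdots s_1$ of length $n\ge0$ is {\em defined} on a set $X$ if $s_{k-1}\cdots s_1(X)\subset U_{s_k}$ for $1\le k\le n$. By (1), we can fix $\epsilon_1>0$ such that
\begin{align}\label{EQN:LEBESGUE_NUMBER}
\mbox{every arc of length less than $\epsilon_1$ that meets $\Lambda\cap U_s$ is contained in $U_s$.}
\end{align}
A finitely generated group with no finite orbit gives a system in which every $U_s$ is $\circl$. For foliations we have the following standard fact.

\begin{lemma}\label{LEM:FOLIATION}
Let $\minset$ be an exceptional minimal set as in Theorem A(ii). Then there is a system of class $C^{2+\alpha}$, with $\Lambda$ a Cantor set, whose orbits in $\Lambda$ correspond bijectively to the leaves of $\minset$. The semi-proper leaves correspond to the orbits of endpoints of gaps.
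\end{lemma}

\begin{proof}
Take a finite regular foliated atlas \cite[Chapter 1]{candel-conlon}. We can arrange that its transversals $\tau_i$ are relatively compact open intervals in disjoint larger transversals $\tau_i'$, and that each transition map $\gamma_{ij}$ extends, as a holonomy map, to a neighborhood of the closure of its domain. Choose compact intervals $\sigma_i\subset\tau_i'$ that contain $\overline{\tau_i}$ in their interiors and have endpoints outside $\minset$. Embed the $\sigma_i$ disjointly in $\circl$ and let $\Lambda=\minset\cap\bigcup\sigma_i$.

For each $\gamma_{ij}$, cover the points of $\Lambda$ in the closure of its domain by finitely many small closed intervals with endpoints outside $\Lambda$, and restrict the extension of $\gamma_{ij}$ to each of them. Next, cover the compact set $\Lambda\setminus\bigcup\tau_i$ by finitely many such intervals, each of them equipped with a holonomy map into $\bigcup\tau_i$. Let $\gens$ consist of all these maps and their inverses. Two points of $\Lambda$ lie in the same orbit exactly when they lie on the same leaf, and the lemma follows.
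\end{proof}

\subsection{Escape time}
Fix a non-atomic probability measure $\mu$ with support $\Lambda$. When $\Lambda=\circl$ we take the Lebesgue measure. An arc has positive measure if and only if its interior meets $\Lambda$.

\begin{definition}
A system is {\em expansive} if there is $\epsilon_0>0$ such that every arc $J$ with $\mu(J)>0$ contains a closed arc $J'$ on which some word $g$ is defined and satisfies $\mu(g(J'))\ge\epsilon_0$.

Having fixed $\epsilon_0$, we define the {\em escape time} $T(J)$ of an arc $J$ as the least length of such a word $g$. We let $T(J)=\infty$ if there is none, which happens exactly when $\mu(J)=0$.
\end{definition}

\begin{lemma}\label{LEM:EXPANSIVE}
A system is expansive in each of the following cases:
\begin{itemize}
\item[(a)] $\Lambda$ is a Cantor set;
\item[(b)] the system comes from a group $G$ that acts minimally and preserves no probability measure.
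\end{itemize}
\end{lemma}

\begin{proof}
In Case (a), Sacksteder's theorem \cite{sacksteder} (see also \cite[Section 3.2]{navas-book}) provides $p\in\Lambda$ and a word $f$ with $f(p)=p$ and $f'(p)<1$. Let $V$ be a small closed arc centered at $p$, so that $f(V)\subset V$ and $f^n(V)$ shrinks to $p$. Let $\epsilon_0=\mu(V)$. If $\mu(J)>0$, then some word $h$ sends $p$ into the interior of $J$. For large $n$ the arc $J'=hf^n(V)$ lies in $J$, and the inverse word maps it onto $V$.

In Case (b), the group is not equicontinuous, since otherwise its closure would be a compact group and would preserve a probability measure. Thus there are $\epsilon_0>0$, elements $g_n\in G$, and closed arcs $I_n$ shrinking to a point $p$, with $|g_n(I_n)|\ge\epsilon_0$. Given $J$, choose $h\in G$ sending $p$ into the interior of $J$. For large $n$ we can take $J'=h(I_n)$ and $g=g_nh^{-1}$.
\end{proof}

\begin{lemma}\label{LEM:ESCAPE}
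For an expansive system there is an integer $L$ such that the following hold for closed arcs of length less than $1/2$.
\begin{enumerate}
\item If $J\subset J_1$, then $T(J_1)\le T(J)$.
\item If $\Lambda\cap J\subset J_1\cup J_2\cup J_3$, then $\min_i T(J_i)\le T(J)+L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (1) is immediate. Divide $\circl$ into finitely many arcs, each having measure in $(0,\epsilon_0/9]$, and let $L$ be the largest of their escape times. Every arc of measure at least $\epsilon_0/3$ contains one of them, so its escape time is at most $L$.

To prove (2) we can assume that $T(J)<\infty$. Let $J'\subset J$ and $g$ realize $T(J)$. The three arcs $g(J'\cap J_i)$ cover $\Lambda\cap g(J')$, so one of them has measure at least $\epsilon_0/3$. For this index, $T(J_i)\le T(J)+L$.
\end{proof}

\subsection{Anchors}

\begin{definition}\label{DEF:ANCHORS}
A {\em family of anchors} is a collection $\anchors$ of pairwise disjoint sets, each of which is a point of $\Lambda$ or the closure of a gap, together with a function $w:\anchors\to(0,1]$. We require that whenever $I\in\anchors$ meets $U_s$, we have
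\begin{align*}
I\subset U_s,\qquad s(I)\in\anchors,\qquad\mbox{and}\qquad w(s(I))=\frac{|s(I)|}{|I|}\,w(I).
\end{align*}
When $I=\{x\}$, the quotient stands for $s'(x)$.
\end{definition}

A {\em pair} $P$ consists of two distinct anchors $I=[p,a]$ and $I'=[b,q]$, where $p\le a<b\le q$ and $q-p<1/2$. Its {\em bridge} is $J=[a,b]$ and its {\em hull} is $H=[p,q]$. Let
\begin{align*}
\lambda(P)=\sqrt{\frac{|J|\,|H|}{w(I)\,w(I')}}
\qquad\mbox{and}\qquad
\sigma(P)=\sqrt{(b-p)(q-a)}=\sqrt{|J|\,|H|+|I|\,|I'|}.
\end{align*}

\begin{lemma}\label{LEM:DISTORTION}
There is a constant $C_0$, depending only on the system, such that if $P$ is a pair with $H\subset U_s$ and $|s(H)|<1/2$, then
\begin{align*}
\big|\log\lambda(s(P))-\log\lambda(P)\big|\le C_0\,\sigma(P)^{1+\alpha}.
\end{align*}
\end{lemma}

\begin{proof}
The symmetric function
\begin{align*}
F(x,y)=\log\frac{s(y)-s(x)}{y-x}=\log\int_0^1s'\big(x+t(y-x)\big)\,dt
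\end{align*}
is of class $C^{1+\alpha}$ on $H\times H$, with norm bounded in terms of $s$ alone. By Definition~\ref{DEF:ANCHORS},
\begin{align*}
2\log\frac{\lambda(s(P))}{\lambda(P)}&=F(a,b)+F(p,q)-F(p,a)-F(b,q)\\
&=\int_a^q\big(\partial_2F(p,t)-\partial_2F(b,t)\big)\,dt
=\int_p^b\big(\partial_1F(t,a)-\partial_1F(t,q)\big)\,dt.
\end{align*}
The first integral is $O\big((q-a)(b-p)^\alpha\big)$ and the second is $O\big((b-p)(q-a)^\alpha\big)$. The geometric mean of the two bounds is $O\big(\sigma(P)^{1+\alpha}\big)$.
\end{proof}

\section{Separation of anchors and proof of Theorem D}\label{SEC:SEPARATION}

Fix an expansive system. Let $\kappa\in(0,1/100)$ be so small that:
\begin{itemize}
\item[(K1)] $4\kappa<\epsilon_1$, and $4\kappa\sup s'<1/2$ for every $s\in\gens$;
\item[(K2)] every arc of length at most $2\kappa$ has $\mu$-measure less than $\epsilon_0$;
\item[(K3)] $C_0C_1\kappa^\alpha<\log2$, where $C_1=5+10^4(L+1)(1-2^{-\alpha/2})^{-2}$.
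\end{itemize}
We will prove Theorem D with this $\kappa$. Fix a family of anchors.

Call an anchor $I$ {\em thin} if $|I|\le\kappa\,w(I)$. The generators preserve the ratio $|I|/w(I)$, so they send thin anchors to thin anchors. Call a pair {\em short} if both of its anchors are thin and $\lambda\le\kappa$. If $P$ is a pair of thin anchors with $\lambda(P)\le2\kappa$, then the definitions give
\begin{align}\label{EQN:SIZES}
|J|\le2\kappa\sqrt{w(I)w(I')}\le2\kappa,\qquad |H|\le4\kappa,\qquad\mbox{and}\qquad\sigma(P)^2\le5\kappa^2\,w(I)w(I').
\end{align}

\begin{lemma}\label{LEM:NEIGHBORS}
Two distinct thin anchors with weights in $[D,2D)$ and at distance at most $\kappa D/5$ from each other form a short pair.
\end{lemma}

\begin{proof}
We have $|J|\le\kappa D/5$ and $|H|\le\kappa D/5+4\kappa D$. Hence $\lambda^2\le 21\kappa^2/25$.
\end{proof}

Suppose from now on that Theorem D fails. Two anchors that violate it are thin and form a short pair. Its bridge has positive measure, and therefore finite escape time. Among all short pairs, choose a pair $P_0$ whose bridge $J_0$ has the least escape time $n$. Thus
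\begin{align}\label{EQN:MINIMALITY}
T(J)\ge n\quad\mbox{whenever $J$ is the bridge of a short pair.}
\end{align}
Let $s_n\cdots s_1$ and $J'\subset J_0$ realize $T(J_0)=n$.

\begin{lemma}\label{LEM:PATH}
There is $m$ with $1\le m\le n$ such that $s_m\cdots s_1$ is defined on the hull of $P_0$, and such that the pairs $P_k=s_k\cdots s_1(P_0)$ and their bridges $J_k$ satisfy
\begin{align*}
\lambda(P_m)>2\kappa,\qquad\mbox{while}\qquad\lambda(P_k)\le2\kappa\quad\mbox{and}\quad T(J_k)=n-k\quad\mbox{for }0\le k<m.
\end{align*}
\end{lemma}

\begin{proof}
Suppose that $P_k$ is defined, that $k<n$, and that $\lambda(P_k)\le2\kappa$. The arc $s_k\cdots s_1(J')\subset J_k$ meets $\Lambda$ and lies in $U_{s_{k+1}}$. By (\ref{EQN:SIZES}), (K1), and (\ref{EQN:LEBESGUE_NUMBER}), the hull of $P_k$ lies in $U_{s_{k+1}}$ and its image has length less than $1/2$. Hence the pair $P_{k+1}$ is defined.

We cannot reach $k=n$ with $\lambda(P_n)\le2\kappa$, because $\mu(J_n)\ge\epsilon_0$ would contradict (\ref{EQN:SIZES}) and (K2). Let $m$ be the first index with $\lambda(P_m)>2\kappa$.

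The word $s_n\cdots s_{k+1}$ shows that $T(J_k)\le n-k$. Since $s_k\cdots s_1$ maps $J_0$ onto $J_k$, we also have $n=T(J_0)\le k+T(J_k)$.
\end{proof}

For $1\le k<m$, let $A_k$ and $B_k$ be the two anchors of $P_k$, named so that $w(A_k)\ge w(B_k)$. We say that $k$ has {\em type} $(D,\delta)$ if
\begin{align*}
D,\delta\in\{1,\tfrac12,\tfrac14,\ldots\},\qquad D\le w(A_k)<2D,\qquad\mbox{and}\qquad\delta\le w(B_k)<2\delta.
\end{align*}
In this case $\delta\le D$, and (\ref{EQN:SIZES}) gives
\begin{align}\label{EQN:TYPE_SIZES}
|J_k|\le4\kappa\sqrt{D\delta}\qquad\mbox{and}\qquad\sigma(P_k)^{1+\alpha}\le20\big(\kappa\sqrt{D\delta}\big)^{1+\alpha}.
\end{align}
The next proposition is the main step.

\begin{proposition}\label{PROP:COUNT}
The number of indices of type $(D,\delta)$ is at most $\dfrac{500(L+1)}{\kappa\sqrt{D\delta}}$.
\end{proposition}

\begin{proof}
We count the indices of this type for which $A_k$ lies on the left of $B_k$; the other case is symmetric. Write $J_k=[a_k,b_k]$, so that $a_k$ is the right endpoint of $A_k$ and $b_k$ is the left endpoint of $B_k$. Divide $\circl$ into at most $6/(\kappa D)$ arcs of length at most $\kappa D/5$. Fix one of them and let $K$ be the set of our indices $k$ for which $a_k$ lies in it. We can assume that $K\ne\emptyset$. Choose $j\in K$ with $a_j$ furthest to the left.

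\vspace{0.1in}
\noindent
{\it Claim 1}. For every $k\in K$ we have $a_k\in J_j$.

\vspace{0.05in}
We can assume that $a_k>a_j$. Write $A_k=[p_k,a_k]$. Since distinct anchors are disjoint, $p_k>a_j$. By Lemma~\ref{LEM:NEIGHBORS}, the arc $[a_j,p_k]$ is the bridge of a short pair. If $p_k\ge b_j$, then this bridge contains $J_j$, so its escape time is at most $n-j<n$. This contradicts (\ref{EQN:MINIMALITY}). Hence $p_k<b_j$. In particular $A_k\ne B_j$, so $A_k$ does not contain $b_j$, and therefore $a_k<b_j$. This proves Claim~1.

\vspace{0.1in}
By Claim 1 and (\ref{EQN:TYPE_SIZES}), all the points $b_k$ with $k\in K$ lie in an arc of length $8\kappa\sqrt{D\delta}$. Divide it into at most $41\sqrt{D/\delta}$ arcs of length at most $\kappa\delta/5$.

\vspace{0.1in}
\noindent
{\it Claim 2}. If $k<l$ belong to $K$ and $b_k,b_l$ lie in the same one of these arcs, then $l\le k+L$.

\vspace{0.05in}
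Consider a point $x\in\Lambda\cap J_l$ that is not in $J_k$. If $x<a_k$, then $a_l\le x<a_k$. Since the interior of $A_k$ is disjoint from $\Lambda$, the point $x$ lies in the bridge between $A_l$ and $A_k$. Similarly, if $x>b_k$, then $x$ lies in the bridge between $B_k$ and $B_l$. By Lemma~\ref{LEM:NEIGHBORS}, each of these two bridges, when it occurs, belongs to a short pair.

Thus $\Lambda\cap J_l$ is covered by $J_k$, whose escape time is $n-k$, and by at most two more arcs, whose escape times are at least $n$ by (\ref{EQN:MINIMALITY}). Lemma~\ref{LEM:ESCAPE}(2) gives
\begin{align*}
n-k\le T(J_l)+L=n-l+L.
\end{align*}
This proves Claim 2.

\vspace{0.1in}
It follows that $\#K\le41(L+1)\sqrt{D/\delta}$. We multiply this by $6/(\kappa D)$, and then by $2$ to account for the symmetric case.
\end{proof}

\begin{proof}[Proof of Theorem D]
By (\ref{EQN:SIZES}) we have $\sigma(P_0)^{1+\alpha}\le5\kappa^\alpha$. For the other indices we use (\ref{EQN:TYPE_SIZES}) and Proposition~\ref{PROP:COUNT}:
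\begin{align}\label{EQN:TOTAL}
\sum_{k=0}^{m-1}\sigma(P_k)^{1+\alpha}\le5\kappa^\alpha+10^4(L+1)\,\kappa^\alpha\sum_{D,\delta}(D\delta)^{\alpha/2}\le C_1\kappa^\alpha.
\end{align}
Lemma~\ref{LEM:DISTORTION} and (K3) then give $\lambda(P_m)<2\lambda(P_0)\le2\kappa$. This contradicts Lemma~\ref{LEM:PATH}.
\end{proof}

\begin{remark}\label{REM:C2}
Proposition~\ref{PROP:COUNT} does not use $\alpha>0$. That hypothesis is needed to make the sum in (\ref{EQN:TOTAL}) converge and be small. In class $C^2$ the contribution of a single type to the distortion is small, but we cannot sum over the types.
\end{remark}

\section{Finiteness: proofs of Theorems A and B}\label{SEC:FINITENESS}

\begin{proof}[Proof of Theorem A]
Consider a system in which $\Lambda$ is a Cantor set. It is expansive by Lemma~\ref{LEM:EXPANSIVE}. Let $\sim$ be the equivalence relation on gaps generated by $I\sim s(I)$ whenever $I\subset U_s$. In Case (i) the equivalence classes are the orbits of gaps. In Case (ii) we use the system of Lemma~\ref{LEM:FOLIATION}, and the endpoints of the gaps in one class lie on at most two leaves. It therefore suffices to show that there are finitely many classes.

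Only finitely many gaps contain an endpoint of some $U_s$. We discard their classes. Let $\anchors$ consist of the closures of the remaining gaps. They are pairwise disjoint because $\Lambda$ has no isolated points. If $I\in\anchors$ meets $U_s$, then $I\subset U_s$ and $s(I)\in\anchors$. Every class contains a longest gap, so we can define
\begin{align*}
w(I)=\frac{|I|}{\max\{|I'|\,:\,I'\sim I\}}.
\end{align*}
This makes $\anchors$ a family of anchors, in which every class contains an anchor of weight $1$.

If there were infinitely many classes, there would be infinitely many anchors of weight $1$. They are disjoint, so a sequence of them would shrink to a point. Two of them would then lie in an arc of length at most $\kappa$. Since $\Lambda$ has no isolated points, it has points strictly between them. This contradicts Theorem D.
\end{proof}

\begin{proof}[Proof of Theorem B]
Since $G$ preserves no probability measure, it has no finite orbit. The associated system is expansive by Lemma~\ref{LEM:EXPANSIVE}. The points of $\bounded$, with the weights (\ref{EQN:WEIGHT}), form a family of anchors. An arc of length $\kappa\delta$ cannot contain three points of weight at least $\delta$, because the two outer ones would violate Theorem D. This gives the stated bound with $C=4/\kappa$.

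Taking $\delta=1$ shows that $\NE$ is finite. The supremum of $w$ over any orbit in $\bounded$ equals $1$, and it is attained because only finitely many points have weight at least $1/2$. Finally, the points with $2^{-i}\le w<2^{1-i}$ contribute at most $C\,2^t\,2^{-i(t-1)}$ to $\sum w(x)^t$, and this is summable in $i$ when $t>1$.
\end{proof}

\begin{proof}[Proof of the Corollary to Theorem B]
For large $n$ the points $g_n(x)$ lie in the finite set $\{w\ge w(x)/2\}$. Since they converge to $x$, they are eventually equal to $x$.
\end{proof}

\section{Groups with one end and proof of Theorem C}\label{SEC:ONE_END}

We will use the Schwarzian derivative $Sg=g'''/g'-\frac32(g''/g')^2$, which satisfies
\begin{align}\label{EQN:COCYCLE}
S(g\circ f)=(Sg\circ f)\,(f')^2+Sf.
\end{align}
As explained in Section~\ref{SEC:RELATED}, the proof of the next proposition follows an idea from \cite{FK}.

\begin{proposition}\label{PROP:ONE_END}
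Let $G$ be a finitely generated group of $C^3$ circle diffeomorphisms that acts minimally and preserves no probability measure. If $G$ has one end, then every point of $\NE$ has non-trivial stabilizer.
\end{proposition}

\begin{proof}
Suppose that $z\in\NE$ has trivial stabilizer. Then $g\mapsto g(z)$ is injective and $g'(z)=w(g(z))$. Theorem B therefore gives
\begin{align}\label{EQN:SQUARE_SUMMABLE}
\sum_{g\in G}g'(z)^2<\infty.
\end{align}

\vspace{0.05in}
\noindent
{\bf Step 1}: $Sg(z)$ has a limit as $g$ leaves every finite subset of $G$.

\vspace{0.05in}
Consider the Cayley graph whose edges join $g$ to $sg$, for $s\in\gens$. By (\ref{EQN:COCYCLE}),
\begin{align*}
|S(sg)(z)-Sg(z)|\le C_2\,g'(z)^2,\qquad\mbox{where}\quad C_2=\max_{s\in\gens}\sup|Ss|.
\end{align*}
Given $\epsilon>0$, choose a finite set $E\subset G$ with $\sum_{g\notin E}g'(z)^2<\epsilon$. Since $G$ has one end, all but finitely many of its elements lie in a single component of the complement of $E$. Any two elements $g,h$ of this component are joined by a path that avoids $E$ and has no repeated vertex. Hence $|Sg(z)-Sh(z)|\le C_2\epsilon$, and the limit exists.

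\vspace{0.1in}
\noindent
{\bf Step 2}: There is a continuous function $q:\circl\to\R$ such that
\begin{align}\label{EQN:INVARIANCE}
q=(q\circ f)\,(f')^2+Sf\qquad\mbox{for every }f\in G.
\end{align}

For $y=h(z)$ we have $Sg(y)=\big(S(gh)(z)-Sh(z)\big)/h'(z)^2$. By Step 1, this has a limit $q(y)$ as $g$ leaves every finite set. Passing to the limit in (\ref{EQN:COCYCLE}) gives (\ref{EQN:INVARIANCE}) on the orbit of $z$. It remains to extend $q$ continuously from this dense orbit.

By H\"older's theorem \cite[Section 2.2]{navas-book}, a group acting freely on $\circl$ is Abelian, and so it preserves a probability measure. Thus some $f\in G\setminus\{{\rm id}\}$ has a fixed point. This element has infinite order, and there is a non-degenerate closed arc $V$ whose images $f^k(V)$, $k\ge0$, are pairwise disjoint. The variation of $\log(f^k)'$ on $V$ is then at most the total variation of $\log f'$. Since $\sum_k|f^k(V)|\le1$, we get $\sum_k\sup_V(f^k)'<\infty$. Therefore
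\begin{align*}
S(f^n)=\sum_{k=0}^{n-1}(Sf\circ f^k)\,\big((f^k)'\big)^2
\end{align*}
converges uniformly on $V$. The limit is continuous and agrees with $q$ at the points of the orbit of $z$ in $V$. By minimality, every point of $\circl$ is sent into the interior of $V$ by some element of $G$. Equation (\ref{EQN:INVARIANCE}) then shows that $q$ extends continuously near every point.

\vspace{0.1in}
\noindent
{\bf Step 3}: The action is a finite cover of an action by M\"obius maps.

\vspace{0.05in}
Lift $q$ to $\R$ and let $\varphi:\R\to\R\mathbb{P}^1$ be the ratio of two independent solutions of $\psi''+\frac12q\psi=0$. It is a $C^3$ local diffeomorphism with $S\varphi=q$. Let $\widetilde G$ be the group of all lifts of elements of $G$ to $\R$. By (\ref{EQN:INVARIANCE}) we have $S(\varphi\circ g)=S\varphi$ for all $g\in\widetilde G$. Hence there is a homomorphism $\rho:\widetilde G\to\PSL$ with $\varphi\circ g=\rho(g)\circ\varphi$.

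Let $A$ be the image under $\rho$ of the central element $x\mapsto x+1$, and suppose that $A\ne{\rm id}$. The centralizer of $A$ in $\PSL$ is a one-parameter group, and it contains $\rho(\widetilde G)$. We pull back its generating vector field by $\varphi$ and obtain a continuous $G$-invariant vector field $X$ on $\circl$ with finitely many zeros. By minimality it has no zeros. Then $dx/|X|$ is a finite invariant measure, contrary to our hypothesis.

Thus $A={\rm id}$. It follows that $\varphi$ descends to a finite covering $\circl\to\R\mathbb{P}^1$ and that $\rho$ descends to $G$.

\vspace{0.1in}
\noindent
{\bf Step 4}: Conclusion.

\vspace{0.05in}
Let $\Gamma=\rho(G)$ and $\xi=\varphi(z)$. The derivative of the covering $\varphi$ is bounded away from $0$ and $\infty$, so (\ref{EQN:SQUARE_SUMMABLE}) gives $\sum_{\gamma\in\Gamma}\gamma'(\xi)^2<\infty$. In particular, $\Gamma$ is discrete. It is finitely generated and acts minimally on $\R\mathbb{P}^1$, so it is non-elementary and $\xi$ is a limit point.

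Every limit point of a finitely generated non-elementary Fuchsian group is either a parabolic fixed point or a conical limit point \cite[Theorem 10.2.5]{beardon}. In the first case $\gamma'(\xi)=1$ for infinitely many $\gamma\in\Gamma$, and in the second case $\gamma'(\xi)$ is unbounded. Both contradict the convergence of the series.
\end{proof}

The remaining cases of Theorem C are covered by three known results.

\begin{theorem}[Katok, Herman; see {\cite[Theorem 3.5.1]{navas-book}}]\label{THM:KH}
A $C^2$ circle diffeomorphism with irrational rotation number acts ergodically.
\end{theorem}

\begin{theorem}[Deroin, Kleptsyn, Navas \cite{DKN1}]\label{THM:DKN}
A finitely generated group of $C^2$ circle diffeomorphisms that acts minimally and has Property $(\star)$ acts ergodically.
\end{theorem}

\begin{theorem}[Alvarez et al.\ \cite{AFK}, building on \cite{DKN2}]\label{THM:AFK}
A finitely generated, locally discrete group of real-analytic circle diffeomorphisms that acts minimally and has infinitely many ends has Property $(\star)$.
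\end{theorem}

\begin{proof}[Proof of Theorem C]
Suppose first that $G$ preserves a probability measure. By minimality this measure has full support and no atoms, so $G$ is topologically conjugate to an infinite group of rotations. Being finitely generated, $G$ contains an element with irrational rotation number, and Theorem~\ref{THM:KH} applies.

Suppose now that $G$ preserves no probability measure. By Theorem~\ref{THM:DKN} it suffices to prove Property $(\star)$. If it fails, then by analyticity some $z\in\NE$ has trivial stabilizer.

We claim that $G$ is then locally discrete. Indeed, let $g_n\in G$ converge to the identity in the $C^1$ topology on an open arc. This arc contains a point $x$ of the orbit of $z$, and $x\in\bounded$. By the Corollary to Theorem B we have $g_n(x)=x$ for large $n$. The stabilizer of $x$ is trivial, so $g_n={\rm id}$ for large $n$.

A finitely generated group has $0$, $1$, $2$, or infinitely many ends. With $0$ or $2$ ends, $G$ would be finite or virtually cyclic, and would preserve a probability measure. Proposition~\ref{PROP:ONE_END} rules out one end, and Theorem~\ref{THM:AFK} rules out infinitely many. This contradiction shows that $G$ has Property~$(\star)$.
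\end{proof}

\end{document}
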